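# A counterexample to Erdős's conjecture on graphs of girth five

Claude

*Autonomous unpublished manuscript*

**Abstract.** Erdős conjectured that an $n$-vertex graph with no triangle and no four-cycle has at most $(1+o(1))(n/2)^{3/2}$ edges, so that incidence graphs of projective planes are asymptotically extremal. We disprove this by constructing graphs of girth at least five with more than $1.0085\,(n/2)^{3/2}$ edges, for arbitrarily large $n$. The conjecture fails even for 3-colourable graphs. We also show that its analogue for triangle-free $K_{2,t}$-free graphs fails for every $t\ge2$.

## 1. Introduction

Let $\mathrm{ex}(n,\mathcal F)$ be the maximum number of edges in an $n$-vertex graph containing no member of $\mathcal F$ as a subgraph. Let $z(n,F)$ be the maximum number of edges in a bipartite $n$-vertex $F$-free graph. The bound of Kővári, Sós and Turán [15] and a construction of Füredi [10] give
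$$z(n,K_{2,t})=(1+o(1))\sqrt{t-1}\,(n/2)^{3/2}\qquad(t\ge2).\tag{1}$$
In particular, $\mathrm{ex}(n,\{C_3,C_4\})\ge z(n,C_4)=(1+o(1))(n/2)^{3/2}$.

The study of $\mathrm{ex}(n,\{C_3,C_4\})$ goes back to a 1938 paper of Erdős [5]. In 1975 he conjectured that the bipartite construction is asymptotically optimal.

**Conjecture** (Erdős [6]; restated by Erdős and Simonovits [8]).
$$\mathrm{ex}(n,\{C_3,C_4\})=(1+o(1))(n/2)^{3/2}.$$

### Previous results

The best known bounds on the leading constant were
$$\frac1{2\sqrt2}\le\limsup_{n\to\infty}\frac{\mathrm{ex}(n,\{C_3,C_4\})}{n^{3/2}}\le\frac12;$$
see [11, 12]. Improvements on the bipartite construction had affected only lower-order terms. Parsons [17] gained $\Omega(n)$ edges for infinitely many $n$. The best result, due to Ma and Yang [16], was
$$\mathrm{ex}(n,\{C_3,C_4\})\ge z(n,C_4)+\Omega(n^{5/4}).$$

The conjecture becomes true if the triangle is replaced by any longer odd cycle. This was proved by Erdős and Simonovits [8] for $C_5$, and by Keevash, Sudakov and Verstraëte [14] in general. Allen, Keevash, Sudakov and Verstraëte [2] extended it to
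$$\mathrm{ex}(n,\{C_{2k+1},K_{2,t}\})=(1+o(1))\,z(n,K_{2,t})\qquad(k,t\ge2).\tag{2}$$
Ergemlidze, Győri and Methuku [9] showed that in (2) it suffices to forbid induced copies of $K_{2,t}$, unless $k=t=2$. Cui, Győri, Zhang and Zhu [4] recently determined the asymptotics in that exceptional case.

For $k=1$ the induced and non-induced problems coincide. Allen, Keevash, Sudakov and Verstraëte [2] showed that (2) fails for $k=1$ when $t\ge3$ is odd. This led them to conjecture, against Erdős, that
$$\liminf_{n\to\infty}\frac{\mathrm{ex}(n,\{C_3,C_4\})}{z(n,C_4)}>1.\tag{3}$$

### New results

**Theorem 1.** *For every $q=4^m$ with $m\ge2$, there is a graph with no $C_3$ and no $C_4$ that has*
$$\frac74q^2\ \text{ vertices and }\ \frac{317}{384}q^3-\frac q3\ \text{ edges.}$$
*Consequently*
$$\limsup_{n\to\infty}\frac{\mathrm{ex}(n,\{C_3,C_4\})}{(n/2)^{3/2}}\ge\sqrt{\frac{100489}{98784}}>1.0085,$$
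*and Erdős's conjecture is false. Moreover, $\mathrm{ex}(n,\{C_3,C_4\})\ge1.003\,(n/2)^{3/2}$ for all $n$ in a set of positive lower density.*

This raises the leading constant from $1/(2\sqrt2)=0.35355\ldots$ to $317/(336\sqrt7)=0.35659\ldots$.

The proof uses fields of characteristic two. A variant works in every odd characteristic, and shows that one more colour is already enough to beat bipartite graphs.

**Theorem 2.** *There is a constant $c>0$ such that, for infinitely many $n$, some 3-colourable $n$-vertex graph with no $C_3$ and no $C_4$ has at least $(1+c)(n/2)^{3/2}$ edges.*

The method also covers all even $t$, the values left open in [2]. Thus, for every $t\geq 2$, the triangle is exactly the odd cycle for which (2) fails.

**Theorem 3.** *For every integer $t\ge2$,*
$$\limsup_{n\to\infty}\frac{\mathrm{ex}(n,\{C_3,K_{2,t}\})}{z(n,K_{2,t})}>1.$$

We do not prove (3), which asks for a gain at every large $n$. See Section 6.

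### The idea

Start from a point–line incidence graph with about $2q^2$ vertices and $q^3$ edges, and delete a proportion $\varepsilon$ of the lines. This loses $\varepsilon q^3$ edges. It also lowers the target $(n/2)^{3/2}$ by about $\frac34\varepsilon q^3$, so the net loss is only about $\frac14\varepsilon q^3$.

Two points on a deleted line now have no common neighbour, which leaves room for edges between points. We split the points into about $1/\varepsilon$ parts and put a piece of a different polarity graph on each part. The parts and polarities are chosen so that the same set of deleted lines serves all of them. This adds about $\frac12\varepsilon q^3$ edges and creates no four-cycle.

The only triangles lie inside the parts, and they are edge-disjoint. Deleting one edge from each leaves about $\frac13\varepsilon q^3$ new edges. The construction succeeds because $\frac13>\frac14$.

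Polarity graphs go back to Erdős, Rényi and Sós [7] and Brown [3]. Adding edges inside the sides of an incidence graph is a familiar device in the cage problem [1, 13], and it is also the method of Ma and Yang [16]. In those constructions the new edges lie within sets of size $O(\sqrt n)$, which limits the gain to $O(n^{5/4})$. Our parts have linear size.

## 2. Preliminaries

Throughout, $s$ is a prime power, $q=s^m$ with $m\ge2$, and $V=\mathbb F_q^2$. For $a=(a_1,a_2)$ and $b=(b_1,b_2)$ in $V$, put
$$\langle a,b\rangle=a_1b_2-a_2b_1.$$
This is a nondegenerate alternating bilinear form. In characteristic two it is also symmetric. Our edge counts use the following observation.

> **(A)** If $(a_1,b_1)\ne(0,0)$ and $\gamma\in\mathbb F_q$, then exactly $q$ pairs $(a_2,b_2)$ satisfy $\langle a,b\rangle=\gamma$.

For $z\in V\setminus\{0\}$, define the line
$$\ell_z=\{a\in V:\langle a,z\rangle=1\}.$$
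It has $q$ points. Two distinct points $a,b$ of $\ell_z$ are linearly independent, so the equations $\langle a,z\rangle=\langle b,z\rangle=1$ determine $z$. Hence:

> **(B)** Two distinct points lie on $\ell_z$ for at most one $z$. Equivalently, $|\ell_z\cap\ell_{z'}|\le1$ whenever $z\ne z'$.

Let $H$ be a graph on $V$ and let $Z\subseteq V\setminus\{0\}$. Form $G(H,Z)$ from $H$ by adding, for each $z\in Z$, a new vertex joined to all points of $\ell_z$. We call the new vertices *line vertices*. This graph has $q^2+|Z|$ vertices and $q|Z|+e(H)$ edges.

**Lemma 4.** *Suppose that $H$ has no $C_3$ and no $C_4$, and that any two points at distance one or two in $H$ lie on a line $\ell_z$ with $z\notin Z$. Then $G(H,Z)$ has no $C_3$ and no $C_4$.*

*Proof.* A cycle of length three or four must contain a line vertex. Line vertices are pairwise non-adjacent, so it contains at most two.

If it contains two, then two distinct lines share two points, contrary to (B). If it contains exactly one, the two neighbours of that vertex on the cycle are at distance one or two in $H$. They then lie both on a line indexed by $Z$ and on a line not indexed by $Z$, again contrary to (B). ∎

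The next lemma supplies the parts.

**Lemma 5.** *There are $\mathbb F_s$-subspaces $K\subset U\subset\mathbb F_q$ with $|K|=q/s^2$ and $|U|=q/s$, and a set $\Lambda\subset\mathbb F_q^*$ of size $s+1$ containing $1$, with the following property. The subspaces $\lambda^{-1}U$, for $\lambda\in\Lambda$, cover $\mathbb F_q$, and any two of them intersect exactly in $K$.*

*Proof.* Let $T:\mathbb F_q\to\mathbb F_s$ be a nonzero $\mathbb F_s$-linear map, and choose $\theta\in\mathbb F_q\setminus\mathbb F_s$. The linear map
$$\phi:\mathbb F_q\to\mathbb F_s^2,\qquad \phi(x)=(T(x),T(\theta x)),$$
is onto. Otherwise there would be $(\alpha,\beta)\in\mathbb F_s^2\setminus\{0\}$ with $T((\alpha+\beta\theta)x)=0$ for all $x$, which is impossible because $\alpha+\beta\theta\ne0$.

Put
$$U=\ker T,\qquad K=\ker\phi,\qquad \Lambda=\{1\}\cup\{\theta+\alpha:\alpha\in\mathbb F_s\}.$$
The sets $\lambda^{-1}U=\{x:T(\lambda x)=0\}$ are the preimages under $\phi$ of the $s+1$ one-dimensional subspaces of $\mathbb F_s^2$. The lemma follows. ∎

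Fix such $K,U,\Lambda$, and write
$$\varepsilon=1/s,\qquad X_\lambda=(\lambda^{-1}U)\setminus K\quad(\lambda\in\Lambda).$$
The sets $X_\lambda$ partition $\mathbb F_q\setminus K$. Each is invariant under multiplication by $\mathbb F_s^*$ and satisfies
$$\lambda X_\lambda\subseteq U\setminus\{0\},\qquad |X_\lambda|=\varepsilon(1-\varepsilon)q.$$

## 3. Proof of Theorem 1

Take $s=4$, so that $|U|=q/4$, $|K|=q/16$ and $|X_\lambda|=3q/16$. Put
$$Z=\{z\in V:z_1\notin U\},\qquad |Z|=\tfrac34q^2.$$
Partition $V$ into the five sets
$$P_1=U\times\mathbb F_q,\qquad P_\lambda=X_\lambda\times\mathbb F_q\quad(\lambda\in\Lambda\setminus\{1\}).$$
For every $\lambda\in\Lambda$ and $a\in P_\lambda$ we have $\lambda a_1\in U$.

Define a graph $H^*$ on $V$ by joining $a$ and $b$ when they lie in the same part $P_\lambda$ and
$$\lambda\langle a,b\rangle=1.$$
This relation is symmetric because the characteristic is two. It has no loops because $\langle a,a\rangle=0$.

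### Short cycles

The graph $H^*$ has the following four properties.

**(i)** *Any two neighbours of a point lie on a line $\ell_z$ with $z\notin Z$.*

The neighbours of a nonzero point $c\in P_\lambda$ lie on $\ell_{\lambda c}$, and $\lambda c_1\in U$. The point $0$ is isolated.

**(ii)** *The ends of any edge lie on a line $\ell_z$ with $z\notin Z$.*

Let $ab$ be an edge in $P_\lambda$, and put $z=\lambda(a+b)$. Then
$$\langle a,z\rangle=\lambda\langle a,b\rangle=1,\qquad \langle b,z\rangle=\lambda\langle b,a\rangle=1,$$
and $z_1=\lambda a_1+\lambda b_1\in U$.

**(iii)** *There is no four-cycle.*

Two non-isolated points $c\neq c'$ of the same part $P_\lambda$ have all their common neighbours in $\ell_{\lambda c}\cap\ell_{\lambda c'}$. By (B), this set has at most one point. Points in different parts have no common neighbour.

**(iv)** *An edge $ab$ in $P_\lambda$ lies in exactly one triangle if $a+b\in P_\lambda$, and in none otherwise.*

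If $c$ is a common neighbour of $a$ and $b$, then $a,b\in\ell_{\lambda c}$. By (B) and the proof of (ii), $c=a+b$. Conversely, if $a+b\in P_\lambda$, the calculation in (ii) shows that it is adjacent to both $a$ and $b$.

By (iv), the triangles of $H^*$ are edge-disjoint. Delete one edge from each, and call the resulting graph $H$. By (i)–(iii) and Lemma 4, the graph $G=G(H,Z)$ has no $C_3$ and no $C_4$.

### Counting edges

By (A), the graph $H^*[P_1]$ has $q(|U|^2-1)/2$ edges, since the pair $a_1=b_1=0$ contributes none. The set $P_1$ is closed under addition, so every one of these edges lies in a triangle. Hence
$$e(H[P_1])=\frac23\cdot\frac q2\left(\frac{q^2}{16}-1\right)=\frac{q^3}{48}-\frac q3.$$

Now let $\lambda\ne1$. By (A),
$$e(H^*[P_\lambda])=\frac q2\left(\frac{3q}{16}\right)^2=\frac{9q^3}{512}.$$
The set $X_\lambda$ is the union of the three nonzero cosets of $K$ in $\lambda^{-1}U$. For $a_1,b_1\in X_\lambda$, we have $a_1+b_1\in X_\lambda$ exactly when $a_1$ and $b_1$ lie in different cosets. Each triangle contains six ordered pairs of adjacent vertices. So, by (A) and (iv), the number of triangles in $H^*[P_\lambda]$ is
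$$\frac q6\cdot\frac{3q}{16}\cdot\frac{2q}{16}=\frac{2q^3}{512}.$$
Thus $e(H[P_\lambda])=7q^3/512$.

Altogether, $G$ has $N=\frac74q^2$ vertices and
$$e(G)=\frac34q^3+\left(\frac{q^3}{48}-\frac q3\right)+4\cdot\frac{7q^3}{512}=\frac{317}{384}q^3-\frac q3.$$
As $m\to\infty$,
$$\frac{e(G)^2}{(N/2)^3}\longrightarrow\left(\frac{317}{384}\right)^2\left(\frac87\right)^3=\frac{100489}{98784}>1.0085^2.$$

### Other values of $n$

Suppose $0.99N\le n\le N$. A uniformly random set of $n$ vertices of $G$ spans, on average,
$$e(G)\,\frac{n(n-1)}{N(N-1)}\ge\bigl(1.0085\sqrt{0.99}-o(1)\bigr)(n/2)^{3/2}$$
edges. For large $m$ this exceeds $1.003\,(n/2)^{3/2}$. Consecutive values of $N$ differ by a factor of $16$, so these integers $n$ form a set of positive lower density. ∎

## 4. Proof of Theorem 2

In odd characteristic the form $\langle\cdot,\cdot\rangle$ is not symmetric, so we put a bipartite graph on each part. To first order in $\varepsilon$, this exactly repays the loss from the deleted lines. The gain comes from restoring some lines that meet few of the new edges at both ends.

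Fix any odd prime $p$, let $s$ be a power of $p$, and put $\delta=1/(2p)$. Fix an ordered $\mathbb F_p$-basis of $U$, and call the coordinates of $u\in U$ in this basis its *digits*. We say that $u$ is

- *positive* if $u\ne0$ and its first nonzero digit lies in $\{1,\dots,(p-1)/2\}$;
- *negative* if $-u$ is positive;
- *small* if its first digit is zero.

Let $R$ be the set of small negative elements. Then $|R|=\delta\varepsilon q-\frac12$, and there are equally many small positive elements. Put
$$Z=\{z\in V:z_1\notin U\ \text{ or }\ z_1\in R\},\qquad |Z|=\bigl(1-(1-\delta)\varepsilon\bigr)q^2-\frac q2.$$

For $\lambda\in\Lambda$, let
$$A_\lambda=\{a\in X_\lambda\times\mathbb F_q:\lambda a_1\text{ is negative}\},\qquad B_\lambda=\{b\in X_\lambda\times\mathbb F_q:\lambda b_1\text{ is positive}\}.$$
These sets are pairwise disjoint. Define $H$ on $V$ by joining $a\in A_\lambda$ to $b\in B_\lambda$ when $\lambda\langle a,b\rangle=1$ and the elements $\lambda a_1,\lambda b_1$ are not both small. The graph $H$ is bipartite, so $G=G(H,Z)$ is 3-colourable.

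**Short cycles.** The neighbours in $H$ of $a\in A_\lambda$ lie on $\ell_{-\lambda a}$, and those of $b\in B_\lambda$ lie on $\ell_{\lambda b}$. By (B), $H$ has no four-cycle. The elements $-\lambda a_1$ and $\lambda b_1$ are positive, so neither $-\lambda a$ nor $\lambda b$ belongs to $Z$.

If $ab$ is an edge, then both $a$ and $b$ lie on $\ell_z$, where $z=\lambda(b-a)$. Here $z_1=\lambda b_1+(-\lambda a_1)$ is a sum of two positive elements of $U$. Their first digits lie in $\{0,\dots,(p-1)/2\}$ and are not both zero. Hence $z_1$ is an element of $U$ that is not small, and so $z\notin Z$.

By Lemma 4, $G$ has no $C_3$ and no $C_4$.

**Counting edges.** Since $X_\lambda=-X_\lambda$, exactly half of the elements of $\lambda X_\lambda$ are positive and half are negative. By (A),
$$e(H)\ge(s+1)\,q\left(\frac{|X_1|^2}{4}-|R|^2\right)\ge\varepsilon(1+\varepsilon)\left(\frac{(1-\varepsilon)^2}{4}-\delta^2\right)q^3.$$
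Let $n=q^2+|Z|$. With $s$ fixed,
$$\liminf_{m\to\infty}\frac{e(G)}{(n/2)^{3/2}}\ge
\frac{1-(1-\delta)\varepsilon+\varepsilon(1+\varepsilon)\left(\frac14(1-\varepsilon)^2-\delta^2\right)}{\left(1-\frac12(1-\delta)\varepsilon\right)^{3/2}}.$$
The right-hand side equals
$$1+\delta\left(\tfrac14-\delta\right)\varepsilon+O(\varepsilon^2).$$
Since $0<\delta\le\frac16$, this exceeds $1$ when $s$ is a sufficiently large power of $p$. ∎

## 5. Proof of Theorem 3

For odd $t\ge3$ the theorem follows from [2], where it is proved that
$$\liminf_{n\to\infty}\frac{\mathrm{ex}(n,\{C_3,K_{2,2j+1}\})}{z(n,K_{2,2j+1})}\ge\frac{j+1}{\sqrt{j(j+2)}}\qquad(j\ge1).$$
For even $t$ we combine the construction of Section 3 with Füredi's idea [10] of taking a quotient by a multiplicative subgroup.

Let $r=t-1$. Since $r$ is odd, there is a power of two $d\ge2$ with $r\mid d-1$. Let $\Gamma$ be the subgroup of order $r$ in $\mathbb F_d^*$. Take $s$ to be a power of $d$, so that $\mathbb F_d\subseteq\mathbb F_s\subset\mathbb F_q$. For $a\in V\setminus\{0\}$, write $[a]=\Gamma a$.

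The following replaces (B).

> **(C)** If $[a]\ne[b]$, then at most $r$ classes $[w]$ satisfy $\langle a,w\rangle\in\Gamma$ and $\langle b,w\rangle\in\Gamma$.

Indeed, if $a$ and $b$ are linearly independent, there are exactly $r^2$ such vectors $w$, and they form $r$ classes. If $b=\alpha a$, the existence of such a $w$ forces $\alpha\in\Gamma$, that is, $[a]=[b]$.

### The graph

Put $P_\lambda=X_\lambda\times\mathbb F_q$ for every $\lambda\in\Lambda$, now including $\lambda=1$. These sets are disjoint and $\Gamma$-invariant. The graph $G^*$ has two disjoint sets of vertices:

- a *point* $[a]$ for each class in $V\setminus\{0\}$;
- a *line* $[z]$ for each class with $z_1\notin U$.

Join a point $[a]$ to a line $[z]$ if $\langle a,z\rangle\in\Gamma$. Join two points $[a],[b]$ if $a,b\in P_\lambda$ for some $\lambda$ and $\lambda\langle a,b\rangle\in\Gamma$. Let $H^*$ be the subgraph induced by the points.

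Give each line $[z]$ the *label* $[z]$, and each point $[a]$ with $a\in P_\lambda$ the label $[\lambda a]$. Every neighbour of a point $[c]$ then has a label $[w]$ with $\langle c,w\rangle\in\Gamma$.

Distinct neighbours of a point have distinct labels. This is because labels of lines have first coordinate outside $U$, labels of points have first coordinate in $U$, and all points adjacent to a given point lie in the same part.

### $G^*$ is $K_{2,t}$-free

The common neighbours of two distinct points have distinct labels. By (C), there are at most $r$ of them.

Now let $u\neq v$ be vertices, at least one of which is a line. All their common neighbours are points. If they have a common neighbour, then $u$ and $v$ have distinct labels. Applying (C) to these two labels again gives at most $r$ common neighbours.

### Removing the triangles

Every triangle of $G^*$ contains an edge $[a][b]$ of $H^*$, say with $a,b\in P_\lambda$. Let $[w]$ be the label of its third vertex, and put
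$$\alpha=\langle a,w\rangle,\qquad\beta=\langle b,w\rangle,\qquad\gamma=\lambda\langle a,b\rangle.$$
All three lie in $\Gamma\subseteq\mathbb F_d$. Since $a$ and $b$ are linearly independent, the first two equations determine $w$:
$$w=\lambda\gamma^{-1}(\beta a+\alpha b).$$
As $\lambda a_1$ and $\lambda b_1$ lie in the $\mathbb F_s$-subspace $U$, so does $w_1$. The third vertex is therefore a point $[c]$ with $c\in P_\lambda$, and $c\in\mathbb F_da+\mathbb F_db$.

Group the edges $[a][b]$ of $H^*$ according to the two-dimensional $\mathbb F_d$-space $E=\mathbb F_da+\mathbb F_db$. We have just shown that all three edges of any triangle of $G^*$ belong to one group.

The edges in the group of $E$ form a graph that is properly coloured by $[a]\mapsto\mathbb F_da$. The colours are the $d+1$ one-dimensional subspaces of $E$. Split these colours uniformly at random into sets of sizes $d/2$ and $d/2+1$. Each edge crosses the split with probability
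$$\kappa=\frac{d+2}{2(d+1)}>\frac12.$$
So each group has a bipartite subgraph containing at least a proportion $\kappa$ of its edges. Keep one such subgraph from each group, together with all point–line edges. The resulting spanning subgraph $G$ of $G^*$ has no triangle and no $K_{2,t}$.

### Counting edges

The graph $G$ has $n=((2-\varepsilon)q^2-1)/r$ vertices. There are $(1-\varepsilon)q^2/r$ lines, each of degree $q$.

By (A), each $P_\lambda$ contains $rq|X_\lambda|^2$ ordered pairs $(a,b)$ with $\lambda\langle a,b\rangle\in\Gamma$. Each edge of $H^*$ corresponds to $2r^2$ such pairs. Hence
$$e(H^*)=\frac{(s+1)q|X_1|^2}{2r}=\frac{\varepsilon(1+\varepsilon)(1-\varepsilon)^2}{2r}\,q^3.$$
With $s$ fixed, (1) gives
$$\liminf_{m\to\infty}\frac{e(G)}{z(n,K_{2,t})}\ge\frac{1-\varepsilon+\frac\kappa2\,\varepsilon(1+\varepsilon)(1-\varepsilon)^2}{(1-\varepsilon/2)^{3/2}}=1+\frac{\varepsilon}{4(d+1)}+O(\varepsilon^2).$$
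This exceeds $1$ when $s$ is a sufficiently large power of $d$. ∎

## 6. Concluding remarks

The relative gain in each construction is $O(1/s)$, so a constant-factor gain requires $\mathbb F_q$ to have a subfield of bounded size. This is why we obtain a set of $n$ of positive density rather than all large $n$.

Conjecture (3) remains open. By Theorem 1, either it is true or $\mathrm{ex}(n,\{C_3,C_4\})/n^{3/2}$ has no limit. The value of the upper limit is also open, and the bounds are now
$$\frac{317}{336\sqrt7}\le\limsup_{n\to\infty}\frac{\mathrm{ex}(n,\{C_3,C_4\})}{n^{3/2}}\le\frac12.$$
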